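\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}\newcommand{\fv}{\mathfrak v}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\bC}{\mathbf C}\newcommand{\bR}{\mathbf R}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}

\begin{document}

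\title[Global heat kernel estimates on homogeneous bundles]{Sharp global estimates for the heat kernel on homogeneous vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove matching upper and lower bounds, uniform in time and space, for the heat kernel on every homogeneous vector bundle over a symmetric space of noncompact type. The bounds are explicit. They are built from the projection which defines Vogan's lambda map and from the Schubert classes of the closed $K_\bC$-orbits in the flag variety. This extends the theorem of Anker, Ji and Ostellari from functions to all bundles, and the decay rates of Shen, Song and Tang from the diagonal to all pairs of points.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Background}
In this article we determine, up to multiplicative constants, the size of the heat kernel on an arbitrary homogeneous vector bundle over a symmetric space of noncompact type.

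Let $G$ be a connected linear semisimple Lie group with maximal compact subgroup $K$, and let $X=G/K$. Let $\tau:K\to {\rm U}(E)$ be an irreducible representation with highest weight $\lambda$. The Casimir operator $C^{\fg,X}$ acts on the sections of $G\times_KE$, and $\exp(-\frac t2C^{\fg,X})$ is given by a kernel $p_t:G\to\End(E)$. This kernel is determined by its values $p_t(e^Y)$, where $Y$ runs over a closed Weyl chamber $\fa_+\subset\fp$. The heat kernels of the Hodge Laplacians and of the squares of the Dirac operators are direct sums of such kernels, up to explicit exponential factors in $t$.

Two cases are well understood. The first is that of the trivial representation, where we write $h_t(Y)$ for $p_t(e^Y)$. After Davies and Mandouvalos \cite{DM} had treated real hyperbolic spaces, Anker and Ji \cite{AJ} and Anker and Ostellari \cite{AO} proved that for all $t>0$ and $Y\in\fa_+$,
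\begin{equation}\label{AJO}
h_t(Y)\asymp t^{-\frac{\dim X}2}\prod_\sigma(1+\sigma(Y))(1+t+\sigma(Y))^{\frac{m_\sigma+m_{2\sigma}}2-1}\,
e^{-\frac t2|\rho_{|\fa}|^2-\rho(Y)-\frac{|Y|^2}{2t}}.
\end{equation}
Here $\sigma$ runs over the indivisible positive restricted roots, $m_\sigma$ is the multiplicity, and $\rho$ is the half sum of the positive roots.

The second case is the diagonal. Shen, Song and Tang \cite{SST} showed that $\Tr p_t(1)\sim\alpha t^\beta e^{\gamma t}$ as $t\to\infty$, for every $\tau$. They computed the three constants, and expressed $\gamma$ through Vogan's lambda map \cite{V,Ca}.

Much less is known for bundles away from the diagonal. Lohou\'e and Mehdi \cite{LM} gave upper bounds for the heat kernel on forms, and Carron and Pedon \cite{CP} studied the resolvent on forms in rank one. Siasos \cite{Si} recently obtained sharp bounds on an invariant subspace of the $1$-forms on real hyperbolic space. We know of no analogue of \eqref{AJO} for general bundles. The scalar proofs use the spherical inversion formula and the maximum principle. For a bundle, several series of representations contribute to the inversion formula, and the kernel is matrix valued.

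\subsection{Bismut's formula away from the diagonal}
The argument of \cite{SST} starts from Bismut's formula \cite[Theorem 6.1.1]{B}, which writes $\Tr p_t(1)$ as an integral of a positive function over $i\fk$. We start from a formula of the same kind for the whole kernel:
\begin{equation}\label{introFJ}
p_t(e^Y)=\int_Q\widehat h_t(e^Y,q)\,\tau(q)\,dq .
\end{equation}
Here $\widehat h_t$ is the scalar heat kernel of the symmetric space of $G_\bC$, which is elementary, and $Q=\exp(i\fk)$. Formula \eqref{introFJ} is an instance of the duality of Flensted-Jensen \cite{FJ1,FJ2}, which Delorme \cite{De} used for $K$-finite functions; see also \cite{Sh} for split groups. We claim no originality for that principle. The work lies in estimating the integral.

\subsection{Main results}
\begin{thm}[Theorems \ref{FJ}, \ref{inner} and \ref{outer}]\label{main}
The endomorphism $p_t(e^Y)$ is positive definite for all $t>0$ and $Y\in\fa_+$. Its norm is as follows.
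\begin{enumerate}
\item For every $\kappa>0$, uniformly for $t\geq1$ and $|Y|\leq\kappa t$,
\[
\|p_t(e^Y)\|\asymp t^{-\frac{\dim\fg}2}\,e^{-\frac t2|\rho|^2-\rho(Y)-\frac{|Y|^2}{2t}}\ \mathcal S_\lambda(t,Y),
\]
where $\mathcal S_\lambda$ is the explicit finite sum of Definition \ref{defS}.
\item For $\kappa$ large enough, uniformly for $t\geq1$ and all $Y\in\fa_+$,
\[
\|p_t(e^Y)\|\asymp h_t(Y)\,\frac{\mathcal S_\lambda(t,Y^\flat)}{\mathcal S_0(t,Y^\flat)},
\]
where $Y^\flat$ is obtained from $Y$ by truncating its simple coordinates at $\kappa t$.
\item Uniformly for $0<t\leq1$ and all $Y\in\fa_+$, we have $\|p_t(e^Y)\|\asymp h_t(Y)$.
\end{enumerate}
\end{thm}

Together with \eqref{AJO}, this gives the order of the kernel everywhere. The constants depend on $G$, $\tau$ and $\kappa$, and we do not compute them.

The sum $\mathcal S_\lambda$ has one term for each pair made of a closed $K_\bC$-orbit in the flag variety and a Schubert class occurring in it. Such a pair gives a cone $\fc$ in a Cartan subspace $\ft_0\subset i\fk$, a half sum of roots $\varrho_\fc$, and an isometric embedding $\iota$ of $\ft_0$ into a Cartan subspace containing $\fa$. The term is $e^{t|\nu_+|^2/2}$ times a product of elementary factors, where $\nu_+$ is the projection onto $\fc$ of
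\[
\nu=\lambda+2\varrho^\fk-\varrho_\fc-\iota^*Y/t .
\]
For $Y=0$, this is the vector studied in \cite{SST}. The estimate is uniform across all the transitions which occur when $\nu$ crosses a wall.

New phenomena already appear for $G={\rm SL}(3,\bR)$ and $\dim\tau=2\ell+1$. If $y_1,y_2$ are the simple coordinates of $Y$, and if the metric comes from the trace form, then
\[
\lim_{t\to\infty}\frac1t\log\frac{\|p_t(e^{tY})\|}{h_t(tY)}=\frac14\big(\ell-1-\min(y_1,y_2)\big)_+^2 .
\]
So the bundle changes the exponential decay in a strip along each wall, and nowhere else.

The main step of the proof is Theorem \ref{key}. It is a two-sided product formula for the average of the heat kernel of $G_\bC$ over a bounded slice transverse to a Bruhat cell. We prove it by induction on the codimension of the cell, using an exact first variation formula. The induction is modelled on the folding of paths in Littelmann's model \cite{Li} and in Euclidean buildings \cite{GL,KM}. For the smallest cell, the formula corresponds to an estimate which Graczyk and Sawyer \cite{GS} proved in type $A$ and conjectured in general.

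\subsection{Organisation of the article}
Section \ref{S1} contains the proof of \eqref{introFJ}, and Section \ref{S2} the constructions with root systems and Schubert cells. The estimates are stated in Section \ref{S3}, and some consequences are drawn in Section \ref{S4}. In Section \ref{S5}, we reduce the estimates to the product formula, which is proved in Section \ref{S6}.

\section{A geometric formula for the heat kernel}\label{S1}
We fix the notation in Section \ref{s11} and describe the symmetric space of $G_\bC$ in Section \ref{s12}. The formula is proved in Section \ref{s13} and illustrated in Section \ref{s14}.

\subsection{Notation}\label{s11}
We write $A\lesssim A'$ if $A\leq cA'$ for a constant $c$, and $A\asymp A'$ if $A\lesssim A'\lesssim A$. For $x\in\bR$, put $x_\pm=\max(\pm x,0)$.

Realise $G$ as a group of real matrices stable under transposition, with $K$ the subgroup of orthogonal matrices. Let $\theta$ be the Cartan involution and $\fg=\fp\oplus\fk$. Let $G_\bC$ and $K_\bC$ be the complexifications, and let $U\subset G_\bC$ be the subgroup of unitary matrices. We extend $\tau$ holomorphically to $K_\bC$.

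Fix a $G$- and $\theta$-invariant form $\langle\,,\rangle$ on $\fg$, positive on $\fp$ and negative on $\fk$. Its complex bilinear extension is a scalar product on $\mathfrak s=\fp\oplus i\fk$, which we use to identify subspaces of $\mathfrak s$ with their duals. As in \cite{SST}, the Casimir $C^\fg$ is the negative of the bi-invariant Laplacian of this form. The kernel $p_t$ is defined by
\[
\big(e^{-\frac t2C^{\fg,X}}s\big)(g)=\int_{G/K}p_t(g^{-1}g')s(g')\,dg',\qquad p_t(kgk')=\tau(k)p_t(g)\tau(k').
\]

\subsection{The symmetric space of $G_\bC$}\label{s12}
Let $\widehat X=\exp\mathfrak s\simeq G_\bC/U$, with the action $g\cdot x=gxg^*$ and the invariant metric for which $d(1,e^Z)=|Z|$. The submanifolds $\exp\fp$ and $Q=\exp(i\fk)=K_\bC\cdot1$ are totally geodesic and orthogonal at $1$. Since the curvature is nonpositive,
\begin{equation}\label{pyth}
d(e^Y,e^V)^2\geq|Y|^2+|V|^2\qquad(Y\in\fp,\ V\in i\fk).
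\end{equation}
The normal exponential map of $Q$ is a diffeomorphism $K_\bC\times_K\fp\to\widehat X$, given by $(k,Y)\mapsto ke^Yk^*$.

Choose maximal abelian subspaces $\fa\subset\fp$ and $\fh\subset\mathfrak s$ with $\fa\subset\fh$. Let $R$ be the root system of $\fh$ in $\fg_\bC$, and $W$ its Weyl group. Choose positive roots $R_+$ compatible with a system of positive restricted roots. Let $\rho$ be their half sum, let $\fh_+$ be the closed positive chamber, and put $\fa_+=\fa\cap\fh_+$.

For $\eta\in\mathfrak s$, put $a_\eta=e^{\eta/2}$. For $g\in G_\bC$, define $Z(g)\in\fh_+$ by $g\in Ua_{Z(g)}U$. Then
\begin{equation}\label{lip}
d(g\cdot1,g'\cdot1)=|Z(g^{-1}g')|,\qquad |Z(g_1gg_2)-Z(g)|\leq|Z(g_1)|+|Z(g_2)|.
\end{equation}
Let $\widehat\Delta$ be the Laplace--Beltrami operator of $\widehat X$. By Gangolli's formula \cite{Ga}, the kernel of $e^{t\widehat\Delta/2}$ is
\begin{equation}\label{gang}
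\widehat h_t(g\cdot1,g'\cdot1)=\frac{e^{-t|\rho|^2/2}}{(2\pi t)^{\dim\fg/2}}\prod_{\alpha\in R_+}\frac{\alpha(Z)/2}{\sinh(\alpha(Z)/2)}\ e^{-|Z|^2/2t},\qquad Z=Z(g^{-1}g').
\end{equation}

\subsection{The formula}\label{s13}
\begin{thm}\label{FJ}
For $t>0$ and $Y\in\fp$, identity \eqref{introFJ} holds, where $dq$ is the Riemannian volume of $Q$. In particular, $p_t(e^Y)$ is positive definite and $p_t(e^{-Y})=p_t(e^Y)$.
\end{thm}

\begin{proof}
A smooth map $\varphi:\fp\to\End(E)$ which is equivariant under conjugation by $K$ defines two smooth functions,
\[
F(ke^Yk')=\tau(k)\varphi(Y)\tau(k')\ \text{ on }G,\qquad \widehat F(ke^Yk^*)=\tau(k)\varphi(Y)\tau(k)^*\ \text{ on }\widehat X.
\]
We claim that $-C^\fg F=\widehat\Delta\widehat F$ on $\exp\fp$. By approximation, we may assume that $\varphi$ is a polynomial. Then $F$ extends holomorphically near any point $e^{Y_0}$. The identity defining $F$ persists for $k,k'\in K_\bC$ close to $1$, so the extension restricts to $\widehat F$ on $\widehat X$. Both $G$ and $\widehat X$ are real forms of $G_\bC$ equipped with its bi-invariant holomorphic metric. The holomorphic Laplacian therefore restricts to $-C^\fg$ on the first and to $\widehat\Delta$ on the second. This proves the claim.

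The function $\widehat F_t(x)=\int_Q\widehat h_t(x,q)\tau(q)\,dq$ has the equivariance of $\widehat F$ and solves the heat equation on $\widehat X$. So the corresponding function $F_t$ on $G$ satisfies $\partial_tF_t=-\frac12C^\fg F_t$. By \eqref{pyth} and \eqref{gang}, for bounded $t$,
\[
\|F_t(e^Y)\|\lesssim t^{-\dim X/2}e^{-|Y|^2/2t}.
\]
After rescaling $Y$ and $\log q$ by $\sqrt t$, dominated convergence shows that $F_t$ is an approximate identity as $t\to0$. Thus, for a smooth compactly supported section $s$, the kernel $F_t$ applied to $s$ gives an $L^2$ solution of the heat equation with initial value $s$. Such a solution is unique, so $F_t=p_t$.

Finally, $\tau(q)$ is positive definite for $q\in Q$. The holomorphic extension of $\theta$ is an isometry of $\widehat X$ which fixes $Q$ and sends $e^Y$ to $e^{-Y}$.
\end{proof}

\begin{re}
For $Y=0$, substituting $q=e^V$ and taking the trace gives Bismut's formula, as stated in \cite[Section 1.5]{SST}. The values $\tau(q)$ depend only on the differential of $\tau$. The proof, and everything below, applies to representations of finite covers of $K$, and hence to spinor bundles.
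\end{re}

\subsection{The example of ${\rm SL}(2,\bR)$}\label{s14}
Normalise the metric so that the roots are $\pm2$, and let $\tau$ be the character of weight $\lambda\geq0$. With $y=|Y|$, Theorem \ref{FJ} reads
\[
p_t(e^Y)=\frac{e^{-t/2}}{(2\pi t)^{3/2}}\int_\bR\frac z{\sinh z}\,e^{\lambda x-z^2/2t}\,dx,\qquad\cosh z=\cosh x\cosh y .
\]
Since $z=|x|+y+O(1)$, we find, for $t\geq1$ and $y\leq\kappa t$,
\[
p_t(e^Y)\asymp t^{-3/2}e^{-\frac t2-y-\frac{y^2}{2t}}\int_0^\infty(1+x+y)\,e^{(\lambda-1-y/t)x-x^2/2t}\,dx .
\]
The three cases of \cite[Section 1.6]{SST} are now governed by the sign of $\lambda-1-y/t$. In higher rank, the analogue of $z$ also depends on an angular variable in $K$. The main difficulty is to integrate over that variable.

\section{Root systems and Schubert cells}\label{S2}
We attach to each chamber in $i\fk$ a set of Weyl group elements in Section \ref{s21}. In Section \ref{s22}, we recall the projection onto a chamber.

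\subsection{Closed orbits in the flag variety}\label{s21}
Let $\ft\subset\fk$ be a Cartan subalgebra and put $\ft_0=i\ft$. Fix positive roots $R_+(\fk)$, with half sum $\varrho^\fk$ and closed chamber $C_+(\fk)\subset\ft_0$. The nonzero weights of $\ft_0$ in $\fg_\bC$ form a root system spanning $\ft_0$; see \cite[Section 2.1]{SST}. Let $\mathscr C$ be the set of its closed chambers which lie in $C_+(\fk)$.

The centraliser of $\ft_0$ in $\mathfrak s$ is maximal abelian, and none of its roots vanishes on $\ft_0$. For $\fc\in\mathscr C$, there is therefore $u_\fc\in U$ such that $\Ad(u_\fc^{-1})$ sends this centraliser to $\fh$ and sends $\fc$ into $\fh_+$. Put
\[
\iota_\fc=\Ad(u_\fc^{-1})_{|\ft_0}:\ft_0\to\fh,\qquad\varrho_\fc=\iota_\fc^*\rho .
\]

Let $B$ and $B^-$ be the Borel subgroups of $G_\bC$ attached to $R_+$ and $-R_+$. We represent the elements of $W$ in $U$. The double coset $B^-wB$ has codimension $\ell(w)$, and its closure is the union of the $B^-w'B$ with $w'\geq w$ in the Bruhat order.

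The group $u_\fc Bu_\fc^{-1}$ is $\theta$-stable and meets $K_\bC$ in a Borel subgroup. Hence $S_\fc=Ku_\fc B/B$ is a closed $K_\bC$-orbit in $G_\bC/B$, of complex dimension $|R_+(\fk)|$.

\begin{defin}
Let $W_\fc$ be the set of $w\in W$ of length $|R_+(\fk)|$ such that $Ku_\fc$ meets $B^-wB$.
\end{defin}

\begin{prop}\label{trans}
The manifold $Ku_\fc$ is transverse to all the double cosets $B^-wB$. If it meets $B^-wB$, then $w\leq w'$ for some $w'\in W_\fc$.
\end{prop}

\begin{proof}
Let $\mathfrak b,\mathfrak b^-$ be the Lie algebras of $B,B^-$. At the point $ku_\fc$, the two tangent spaces span, after right translation, the space $\mathfrak b^-+\fk+\Ad(ku_\fc)\mathfrak b$. This space contains $\mathfrak b^-+\fk_\bC$, which is $\fg_\bC$ by the Iwasawa decomposition.

Take $w'\geq w$ maximal such that $S_\fc$ meets the cell $B^-w'B/B$. The intersection is then closed in $S_\fc$. It is a projective variety inside an affine space, so it is finite. By transversality, $\ell(w')=\dim S_\fc$.
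\end{proof}

Thus $W_\fc$ indexes the Schubert classes which occur in the homology class of $S_\fc$. Brion \cite{Br} showed how to read them off from the weak order on $K_\bC$-orbits.

\subsection{The Langlands projection}\label{s22}
Let $\fc\in\mathscr C$, and let $(\omega_j)$ be the basis of $\ft_0$ dual to the simple roots of $\fc$. Then $\fc=\sum_j\bR_+\omega_j$. Every $\nu\in\ft_0$ can be written uniquely as
\begin{equation}\label{moreau}
\nu=\nu_+-\nu_-,\qquad\nu_+\in\fc,\qquad\langle\nu_-,\omega_j\rangle\geq0\ \text{ for all }j,\qquad\langle\nu_+,\nu_-\rangle=0 .
\end{equation}
The vector $\nu_+$ is the point of $\fc$ nearest to $\nu$. If $\mu\in\fc$, then $(\mu-\varrho_\fc)_+$ is the value of Vogan's lambda map at $\mu$, by \cite{Ca}.

\section{Statement of the main results}\label{S3}
For $t\geq1$ and $x,y\in\bR$, put
\begin{equation}\label{phi}
\phi_t(y,x)=\begin{cases}1+|x|+|y|&\text{if }xy\geq0,\\ \min\{t,(1+|x|)(1+|y|)\}&\text{if }xy<0.\end{cases}
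\end{equation}

\begin{defin}\label{defS}
Let $t\geq1$ and $Y\in\fa_+$. For $\fc\in\mathscr C$ and $w\in W_\fc$, put
\[
\iota=w\iota_\fc,\qquad\nu=\lambda+2\varrho^\fk-\varrho_\fc-\frac{\iota^*Y}t .
\]
Decompose $\nu$ as in \eqref{moreau}, and put
\[
\delta_j=\frac1{\langle\nu_-,\omega_j\rangle+t^{-1/2}},\qquad H_*=t\nu_++\sum_j\delta_j\omega_j .
\]
Define
\[
\mathcal S_\lambda(t,Y)=\sum_{\fc\in\mathscr C}\ \sum_{w\in W_\fc}e^{t|\nu_+|^2/2}\ \prod_j\delta_j\prod_{\alpha\in R_+}\phi_t\big(\alpha(Y),\alpha(\iota H_*)\big).
\]
\end{defin}

\begin{thm}\label{inner}
Let $\kappa>0$. For $t\geq1$ and $Y\in\fa_+$ with $|Y|\leq\kappa t$,
\[
\|p_t(e^Y)\|\asymp t^{-\frac{\dim\fg}2}\,e^{-\frac t2|\rho|^2-\rho(Y)-\frac{|Y|^2}{2t}}\ \mathcal S_\lambda(t,Y).
\]
\end{thm}

Let $\varpi_1,\dots,\varpi_r\in\fa$ be the basis dual to the simple restricted roots. For $Y=\sum_iy_i\varpi_i\in\fa_+$, put $Y^\flat=\sum_i\min(y_i,\kappa t)\varpi_i$.

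\begin{thm}\label{outer}
For $0<t\leq1$ and $Y\in\fa_+$, we have $\|p_t(e^Y)\|\asymp h_t(Y)$. If $\kappa$ is large enough, then for $t\geq1$ and $Y\in\fa_+$,
\[
\frac{\|p_t(e^Y)\|}{h_t(Y)}\asymp\frac{\|p_t(e^{Y^\flat})\|}{h_t(Y^\flat)}\asymp\frac{\mathcal S_\lambda(t,Y^\flat)}{\mathcal S_0(t,Y^\flat)} .
\]
\end{thm}

Theorems \ref{inner} and \ref{outer} are proved in Sections \ref{s53} and \ref{s54}.

\begin{exa}
Let $G={\rm SL}(3,\bR)$, with the trace form, and let $\dim\tau=2\ell+1$. There is one chamber $\fc$, and $\iota_\fc\fc=\{{\rm diag}(x,0,-x):x\geq0\}$. The orbit $S_\fc$ is the curve of flags tangent to a conic, so $W_\fc$ consists of the two simple reflections. For $\{i,i'\}=\{1,2\}$, put
\[
z_i=\ell-1-\frac{y_i}t,\qquad\delta_i=\frac1{(z_i)_-+t^{-1/2}},\qquad x_i=t(z_i)_++\delta_i .
\]
For $t\geq1$ and $|Y|\leq\kappa t$, the norm of $p_t(e^Y)$ is comparable to
\[
t^{-4}e^{-t-y_1-y_2-\frac{|Y|^2}{2t}}\sum_{i=1,2}e^{t(z_i)_+^2/4}\,\delta_i\,\min\{t,(1+y_{i'})x_i\}\,(y_i+x_i)(y_1+y_2+x_i).
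\]
For $\ell=0$, we have $x_i\asymp\delta_i\asymp1$ and we recover \eqref{AJO}. The case $\ell=2$ is that of $1$-forms. The representation with $\ell=3$ occurs in the $2$-forms and gives $t^{-1/2}$ on the diagonal, in agreement with \cite[Section 4.5]{SST}.
\end{exa}

\section{Applications}\label{S4}
We give three consequences, concerning the exponential rate, differential forms, and discrete series.

\subsection{The exponential rate}
Every factor in $\mathcal S_\lambda(t,tY)$ other than the exponential lies between two powers of $t$. This gives the following.

\begin{cor}
For $Y\in\fa_+$,
\[
\lim_{t\to\infty}\frac{\log\|p_t(e^{tY})\|}t=\frac12\max_{\fc,\ w\in W_\fc}\big|\big(\lambda+2\varrho^\fk-\varrho_\fc-(w\iota_\fc)^*Y\big)_+\big|^2-\frac{|\rho|^2+|Y|^2}2-\rho(Y).
\]
\end{cor}

For $Y=0$, this is the constant $\underline\gamma_2$ of \cite{SST}.

\subsection{Differential forms}
Let $\mathcal V$ be an irreducible finite dimensional representation of $G$. The Hodge Laplacian on $j$-forms with values in the associated flat bundle is $C^{\fg,X}-C^{\fg,\mathcal V}$, where $C^{\fg,\mathcal V}$ is the Casimir eigenvalue of $\mathcal V$; see \cite[Section 4.5]{SST}. Its heat kernel is $e^{tC^{\fg,\mathcal V}/2}$ times the direct sum of the kernels $p_t$ of the irreducible $K$-summands of $\Lambda^j\fp^*\otimes\mathcal V$. Theorem \ref{main} therefore gives its order at all times and all points, in every degree. By Parthasarathy's formula, the same holds for the squares of the twisted Dirac operators.

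\subsection{Discrete series}
Assume that $G$ and $K$ have the same rank, and that $\Lambda=\lambda+2\varrho^\fk-\varrho_\fc$ lies in the interior of $\fc$ for some $\fc\in\mathscr C$. By \cite[Sections 4.1 and 4.3]{SST}, the bottom of the spectrum of $C^{\fg,X}$ is then an isolated eigenvalue, equal to $|\rho|^2-|\Lambda|^2$. It belongs to the discrete series with parameter $\Lambda$. Let $\Pi$ be the kernel of the projection onto this eigenspace.

\begin{cor}
For $Y\in\fa_+$,
\[
\|\Pi(e^Y)\|\asymp e^{-\rho(Y)}\sum_{w\in W_\fc}e^{-\langle w\iota_\fc\Lambda,Y\rangle}.
\]
\end{cor}

\begin{proof}
As $t\to\infty$, the kernel $e^{t(|\rho|^2-|\Lambda|^2)/2}p_t$ tends pointwise to $\Pi$. Fix $Y$, and apply Theorem \ref{inner} with $\kappa=1$.

The function $\langle\lambda+2\varr^{\fk},H\rangle-\max_{\fc'}\langle\varrho_{\fc'},H\rangle-|H|^2/2$ is strictly concave on $C_+(\fk)$ and has a critical point at $\Lambda$. Its maximum on a chamber $\fc'$ is $\frac12|(\lambda+2\varrho^\fk-\varrho_{\fc'})_+|^2$. Hence the chambers $\fc'\neq\fc$ contribute exponentially less than $\fc$.

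For the chamber $\fc$ and large $t$, we have $\nu_+=\Lambda-\iota^*Y/t$ and $\delta_j=\sqrt t$, and every factor $\phi_t$ is comparable to $t$. Since $\dim\fg=\dim\ft+2|R_+|$, the powers of $t$ cancel.
\end{proof}

The decay of discrete series matrix coefficients has been studied in \cite{TV,Mi}, and its relation to orbits in the flag variety in \cite{Os}. The point of the corollary is that the bound is two-sided on the whole closed chamber.

\section{Global behaviour of the heat kernel}\label{S5}
We now prove Theorems \ref{inner} and \ref{outer}, assuming the product formula of Theorem \ref{key}. Section \ref{s51} gives first estimates, and Section \ref{s52} introduces the functional to which the product formula applies. Sections \ref{s53} and \ref{s54} contain the two proofs.

\subsection{First estimates}\label{s51}
For $g\in G_\bC$ and $Z=Z(g)$, put
\[
f_t(g)=\prod_{\alpha\in R_+}(1+\alpha(Z))\ e^{-\rho(Z)-|Z|^2/2t}.
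\]
The norm of a positive matrix is comparable to its trace. By Theorem \ref{FJ} and \eqref{gang},
\begin{equation}\label{Itau}
\|p_t(e^Y)\|\asymp t^{-\frac{\dim\fg}2}e^{-\frac t2|\rho|^2}\,\cI_\tau,\qquad\cI_\tau=\int_Qf_t(a_Yq^{1/2})\Tr\tau(q)\,dq .
\end{equation}
We write $\cI_1$ for this integral when $\tau$ is trivial.

By \eqref{lip}, if $t\geq1$, if $|Z(g)|=O(t)$, and if $g_1,g_2$ stay in a compact set, then
\begin{equation}\label{slow}
f_t(g_1gg_2)\asymp f_t(g).
\end{equation}
For arbitrary $t$ and $Y$, put $D(q)=(d(e^{-Y},q)^2-|Y|^2)/2t$. By \eqref{pyth} and \eqref{lip},
\begin{equation}\label{crude}
f_t(a_Yq^{1/2})\Tr\tau(q)=f_t(a_Y)\,e^{-D(q)+O(1+|\log q|)},\qquad D(q)\geq\frac{|\log q|^2}{2t}.
\end{equation}
In exponential coordinates, the density of $dq$ is also $e^{O(|\log q|)}$.

\subsection{A functional attached to two chambers}\label{s52}
Let $\cC,\cD$ be closed Weyl chambers of $\fh$. Denote by $B_\cC$ and $\rho_\cC$ the Borel subgroup and the half sum of the roots positive on $\cC$. An \emph{inversion} of $(\cC,\cD)$ is a root which is positive on $\cC$ and negative on $\cD$. Choose unit root vectors $E_\beta$. With sums over the inversions, put
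\[
N=\exp\Big(\sum_\beta\bC E_\beta\Big),\qquad\Omega=\Big\{\exp\sum_\beta z_\beta E_\beta:|z_\beta|\leq1\Big\}.
\]
Then $N$ is a unipotent group, with Haar measure $dn=\prod dz_\beta$.

\begin{defin}
For $\eta\in\cC$ and $\xi\in\cD$, put
\begin{align*}
J_{\cC,\cD}(\eta,\xi)&=e^{\rho_\cC(\eta)+\rho_\cD(\xi)}\int_\Omega f_t(a_\eta na_\xi)\,dn,\\
\Phi(\eta,\xi)&=e^{-|\eta+\xi|^2/2t}\prod_{\alpha\in R_+}\phi_t(\alpha(\eta),\alpha(\xi)).
\end{align*}
\end{defin}

Both are invariant under the simultaneous action of $W$ on all their arguments. In the rest of this subsection and in Section \ref{S6}, we fix $\kappa>0$ and assume that
\begin{equation}\label{range}
t\geq1,\qquad\rho_\cC(\eta)+\rho_\cD(\xi)\leq\kappa t .
\end{equation}

If $b\in B_{-\cC}$ and $b'\in B_\cD$ stay in compact sets, then $a_\eta ba_\eta^{-1}$ and $a_\xi^{-1}b'a_\xi$ are bounded. By \eqref{slow}, for bounded $g$,
\begin{equation}\label{quasi}
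f_t(a_\eta bgb'a_\xi)\asymp f_t(a_\eta ga_\xi).
\end{equation}
Conjugation by a suitable element of $\exp\fh$ contracts $N$. So replacing $\Omega$ by any bounded neighbourhood of $1$ in $N$ changes $J_{\cC,\cD}$ by a bounded factor.

\begin{lem}\label{loc}
Let $M\subset G_\bC$ be a real submanifold which is transverse to $B_{-\cC}wB_\cD$ at a point $g_0$. Fix a smooth positive density on $M$. For every small enough neighbourhood $M'$ of $g_0$ in $M$,
\[
e^{\rho_\cC(\eta)+\rho_\cD(\xi)}\int_{M'}f_t(a_\eta ga_\xi)\,dg\asymp J_{\cC,w\cD}(\eta,w\xi).
\]
\end{lem}

\begin{proof}
By \eqref{quasi}, we may assume that $g_0=w$. Since $wa_\xi=a_{w\xi}w$ and $w\in U$, we may then replace $(\cD,\xi)$ by $(w\cD,w\xi)$ and assume that $g_0=1$.

Let $N'$ be the intersection of the unipotent radicals of $B_{-\cC}$ and $B_{-\cD}$. Multiplication is a diffeomorphism of $N'\times N\times B_\cD$ onto an open neighbourhood of $1$. Let $n(g)$ be the middle component of $g$. Near $1$, the fibre $n(g)=1$ is the double coset $B_{-\cC}B_\cD$. By transversality, $g\mapsto n(g)$ is a submersion on $M$ near $1$. The image of the density on $M'$ is therefore bounded above, and bounded below near $1$. We conclude by \eqref{quasi}.
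\end{proof}

\begin{thm}\label{key}
Under \eqref{range}, we have $J_{\cC,\cD}(\eta,\xi)\asymp\Phi(\eta,\xi)$. Moreover, if $\eta,\xi\in\fh_+$ and $w'\leq w$, then $\Phi(\eta,w'\xi)\lesssim\Phi(\eta,w\xi)$.
\end{thm}

This theorem is proved in Section \ref{S6}.

\subsection{Proof of Theorem \ref{inner}}\label{s53}
By \eqref{slow}, the unit ball of $Q$ contributes an amount comparable to $f_t(a_Y)$ to $\cI_\tau$. By \eqref{crude}, if $A$ is large, the region $|\log q|\geq At$ contributes $O(f_t(a_Y))$. We may therefore restrict the integral to $|\log q|\leq At$, for any large fixed $A$.

Write $q=ke^Hk^{-1}$, with $k\in K$ and $H\in C_+(\fk)$. Then $\Tr\tau(q)\asymp e^{\langle\lambda,H\rangle}$. The volume density is a constant multiple of $\prod_{\alpha\in R_+(\fk)}\sinh^2(\alpha(H)/2)$. It is $O(e^{2\langle\varrho^\fk,H\rangle})$ everywhere, and comparable to this exponential away from the walls. Translating $H$ by a fixed regular vector and using \eqref{slow}, we may replace the density by the exponential. Thus
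\[
\cI_\tau\asymp\sum_{\fc\in\mathscr C}\int_{H\in\fc,\ |H|\leq At}e^{\langle\lambda+2\varrho^\fk,H\rangle}\int_Kf_t\big(a_Y\,ku_\fc\,a_{\iota_\fc H}\big)\,dk\,dH .
\]

Cover $Ku_\fc$ by finitely many neighbourhoods as in Lemma \ref{loc}, with $\cC=\cD=\fh_+$. By Proposition \ref{trans} and both parts of Theorem \ref{key}, the integral over $K$ is comparable to
\[
e^{-\rho(Y)-\langle\varrho_\fc,H\rangle}\sum_{w\in W_\fc}\Phi(Y,w\iota_\fc H).
\]
Fix $\fc$ and $w$, and use the notation of Definition \ref{defS}. The corresponding contribution to $\cI_\tau$ is
\begin{equation}\label{cone}
e^{-\rho(Y)-\frac{|Y|^2}{2t}+\frac t2|\nu_+|^2}\int_{H\in\fc,\ |H|\leq At}e^{-\langle\nu_-,H\rangle-\frac{|H-t\nu_+|^2}{2t}}\,\mathcal P(H)\,dH,
\end{equation}
where $\mathcal P(H)=\prod_{\alpha\in R_+}\phi_t(\alpha(Y),\alpha(\iota H))$.

Write $H=\sum_jH_j\omega_j$ and $t\nu_+=\sum_jc_j\omega_j$, and put $b_j=\langle\nu_-,\omega_j\rangle$. By \eqref{moreau}, $b_jc_j=0$, so that $\langle\nu_-,H\rangle=\sum_jb_j|H_j-c_j|$. For some $\epsilon>0$, the exponential in the integral is therefore
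\[
\lesssim\exp\Big(-\epsilon\sum_j|H_j-c_j|/\delta_j\Big).
\]
It is bounded below on the box $c_j+\delta_j\leq H_j\leq c_j+2\delta_j$. This box lies in the domain of integration if $A$ is large.

Each $\alpha(\iota H)$ has constant sign in the interior of $\fc$. Hence $\mathcal P$ is nondecreasing in each $H_j$ there, and $\mathcal P(sH)\leq s^{|R_+|}\mathcal P(H)$ for $s\geq1$. It follows that $\mathcal P(H)\geq\mathcal P(H_*)$ on the box, and that on $\fc$,
\[
\mathcal P(H)\leq\mathcal P(H_*)\Big(1+\sum_j|H_j-c_j|/\delta_j\Big)^{|R_+|}.
\]
So the integral in \eqref{cone} is comparable to $\mathcal P(H_*)\prod_j\delta_j$. By \eqref{Itau}, the theorem follows.\qed

\subsection{Proof of Theorem \ref{outer}}\label{s54}
We will use the following observation. If $\psi$ is a function on $\bR^n$ which vanishes at $0$ and is convex along rays, then for $s\geq1$,
\begin{equation}\label{scale}
\int e^{-\psi(V)/s}\,dV\leq\int e^{-\psi(V/s)}\,dV=s^n\int e^{-\psi(V)}\,dV .
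\end{equation}

Let $t\leq1$. The function $V\mapsto D(e^V)$ on $i\fk$ is convex along rays and is at least $|V|^2/2$. By \eqref{scale}, the function $e^{M|V|}$ has bounded mean for the probability measure proportional to $e^{-D}dV$, for every fixed $M$. By Jensen's inequality, the mean of $e^{-M|V|}$ is bounded below. By \eqref{crude}, both $\cI_\tau$ and $\cI_1$ are comparable to $f_t(a_Y)\int e^{-D}dV$. This proves the first assertion.

Now let $t\geq1$. For $I\subset\{1,\dots,r\}$, write $Y=Y'+Y''$ with $Y'=\sum_{i\in I}y_i\varpi_i$.

\begin{prop}\label{gap}
For every $a\geq1$, there is $b>a$ with the following property. Assume that $y_i\leq at$ for $i\in I$ and $y_i\geq bt$ for $i\notin I$. Then $\cI_\tau/\cI_1$ is comparable to a quantity which depends only on $t$, $I$ and $Y'$.
\end{prop}

\begin{proof}
We may assume that $I\neq\{1,\dots,r\}$. Let $L\subset G_\bC$ be the centraliser of the $\varpi_i$ with $i\notin I$, and let $\mathfrak l$ be its Lie algebra. Put $Q_L=Q\cap L$, and let $\fv$ be the orthogonal complement of $i\fk\cap\mathfrak l$ in $i\fk$. We use normal coordinates along $Q_L$:
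\[
q=le^Vl,\qquad l=q_0^{1/2},\qquad q_0\in Q_L,\quad V\in\fv .
\]
Then $dq=e^{O(|V|)}dq_0\,dV$ and $|\log q|\geq\max(|\log q_0|,|V|)$. Also $f_t(a_Yq^{1/2})=f_t(a_Yla_V)$.

\emph{Step 1: a Busemann function.}
Let $\pi_\omega$ be the irreducible representation of $G_\bC$ with highest weight $\omega$, with a $U$-invariant norm and a unit highest weight vector $v_\omega$. Then $\langle\omega,Z(g)\rangle=2\log\|\pi_\omega(g)\|$. The Iwasawa projection $\mathsf H(g)\in\fh$ is defined by
\[
\langle\omega,\mathsf H(g)\rangle=2\log\|\pi_\omega(g^*)v_\omega\| .
\]
It satisfies $\mathsf H(a_Yg)=Y+\mathsf H(g)$ and $|\mathsf H(g)|\leq|Z(g)|$.

Take for $\omega$ a positive multiple of $\varpi_i$. On $i\fk$, the function $V\mapsto\langle\omega,\mathsf H(a_V)\rangle$ is convex along rays. It vanishes to second order at $0$, because $\fa\perp i\fk$. It is therefore nonnegative, and it is positive unless $Vv_\omega=0$. If $i\notin I$, then $l$ fixes $v_\omega$. If $V\in\fv$ is nonzero, then $Vv_\omega\neq0$ for some $i\notin I$.

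Put $\psi(V)=\langle Y'',\mathsf H(a_V)\rangle/t$ for $V\in\fv$. By the above, $\psi(V)\geq\epsilon b|V|$ for $|V|\geq1$, where $\epsilon>0$ depends only on $G$. Moreover,
\[
2tD(q)\geq|Y+\mathsf H(q^{1/2})|^2-|Y|^2\geq2\langle Y'',\mathsf H(la_V)\rangle=2t\,\psi(V).
\]
Put $\Theta=\int_\fv e^{-\psi}dV$. By \eqref{scale}, for fixed $M$ and $b$ large enough,
\begin{equation}\label{Theta}
\int_\fv e^{-\psi/2+M|V|}\,dV\lesssim\Theta\lesssim\int_{|V|\leq1}e^{-\psi}\,dV .
\end{equation}

\emph{Step 2: the tail.}
We have $D(q)\geq\psi(V)/2+|\log q|^2/4t$. By \eqref{crude} and \eqref{Theta}, there is $A\geq1$, depending only on $G$ and $\tau$, such that the region $|\log q|\geq At$ contributes $O(f_t(a_Y)\Theta)$ to $\cI_\tau$ and to $\cI_1$.

\emph{Step 3: the region $|\log q_0|\leq At$, $|V|\leq At$.}
Here the constants may depend on $a$ and $A$, but not on $b$. Let $Z'$ be the Cartan projection of $a_{Y'}l$ in $L$. Then $|Z'|=O(t)$ and $\langle Y'',Z'\rangle=\langle Y'',Y'\rangle$. For large $b$, we have $Z(a_Yl)=Y''+Z'$, and $\alpha(Y''+Z')\asymp\alpha(Y)$ for the positive roots $\alpha$ which are not roots of $L$. Therefore
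\[
\frac{f_t(a_Yl)}{f_t(a_Y)}\asymp F(q_0):=\prod_{\alpha\in R_+(L)}\frac{1+\alpha(Z')}{1+\alpha(Y')}\ e^{-\rho(Z'-Y')-\frac{|Z'|^2-|Y'|^2}{2t}} .
\]
The function $F$ does not depend on $Y''$, and $F\asymp1$ on the unit ball of $Q_L$.

Put $Z=Z(a_Yla_V)$ and $Z_0=Z(a_Yl)$, so that $|Z-Z_0|\leq|V|$. Let $\omega$ be a multiple of $\varpi_i$ with $i\notin I$. The operator $e^{-\omega(Y)/2}\pi_\omega(a_Y)$ differs from the projection onto $\bC v_\omega$ by $O(e^{-y_i/2})$, while $\|\pi_\omega(la_V)\|\leq e^{O(t)}$. For large $b$, this gives
\[
\langle\varpi_i,Z\rangle=\langle\varpi_i,Y+\mathsf H(a_V)\rangle+O(e^{-y_i/4}).
\]
The same holds for $Z_0$, with $V=0$. Multiplying by $y_i$ and summing, we get $\langle Y'',Z-Z_0\rangle=t\psi(V)+O(1)$. Since $Z_0=Y''+O(t)$ and $|V|\leq At$,
\[
\frac{|Z|^2-|Z_0|^2}{2t}=\psi(V)+O(1+|V|).
\]
Hence, in this region,
\[
f_t(a_Yq^{1/2})\Tr\tau(q)\,dq=f_t(a_Y)\,F(q_0)\Tr\tau(q_0)\,e^{-\psi(V)+O(1+|V|)}\,dq_0\,dV .
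\]

We integrate in $V$ using \eqref{Theta}, and add the tail. For large $b$, we obtain
\[
\cI_\tau\asymp f_t(a_Y)\,\Theta\int_{|\log q_0|\leq At}F(q_0)\Tr\tau(q_0)\,dq_0 .
\]
The tail is absorbed because the last integral is bounded below. The same formula holds for $\cI_1$, and the factor $f_t(a_Y)\Theta$ cancels in the quotient.
\end{proof}

Choose $1=a_0<a_1<\dots<a_{r+1}\leq\kappa$ such that Proposition \ref{gap} applies to each pair $(a_j,a_{j+1})$. One of the $r+1$ intervals $(a_j,a_{j+1})$ contains none of the $r$ numbers $y_i/t$. Then $Y$ and $Y^\flat$ both satisfy the hypothesis of the proposition, with the same $I$ and the same $Y'$. This gives the first comparison in Theorem \ref{outer}. The second follows from Theorem \ref{inner}, applied to $\tau$ and to the trivial representation.\qed

\section{The functional $J$ and the product formula}\label{S6}
It remains to prove Theorem \ref{key}. We compute the first variation of $J$ in Section \ref{s61}, and study the effect of a reflection on $\Phi$ in Section \ref{s62}. The upper and lower bounds are proved in Sections \ref{s63} and \ref{s64}, by induction on the number of inversions.

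If there is no inversion, then $N$ is trivial, $\cC=\cD$, and $J_{\cC,\cC}=\Phi$. If $\beta$ is an inversion of $(\cC,\cD)$, then $(\cC,s_\beta\cD)$ has fewer inversions. For an inversion $\beta$, we put
\[
y_\beta=\beta(\eta)\geq0,\qquad x_\beta=-\beta(\xi)\geq0 .
\]

\subsection{The first variation}\label{s61}
Let $u\in\fh$ be such that $\beta(u)\leq0$ for all inversions $\beta$. Put
\[
\eta_s=\eta+su,\qquad\xi_s=\xi-su\qquad(s\geq0).
\]
As long as this path stays in $\cC\times\cD$, we call it a \emph{transfer}. It preserves $\eta+\xi$. We have $(\rho_\cC-\rho_\cD)(u)=\sum_\beta\beta(u)\leq0$, so it also preserves \eqref{range}.

Let $\Omega_\beta\subset\Omega$ be the face $|z_\beta|=1$, with its Euclidean measure, and put
\[
\mathcal B_\beta(\eta,\xi)=\tfrac12\,e^{\rho_\cC(\eta)+\rho_\cD(\xi)}\int_{\Omega_\beta}f_t(a_\eta na_\xi)\,dn .
\]

\begin{prop}\label{flux}
Along a transfer,
\begin{equation}\label{var}
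-\frac d{ds}J_{\cC,\cD}(\eta_s,\xi_s)=\sum_\beta|\beta(u)|\,\mathcal B_\beta(\eta_s,\xi_s).
\end{equation}
Moreover,
\begin{equation}\label{face}
J_{\cC,s_\beta\cD}(\eta,s_\beta\xi)\lesssim\mathcal B_\beta(\eta,\xi)\lesssim\sum_vJ_{\cC,v\cD}(\eta,v\xi),
\end{equation}
where $v$ runs over the elements of $W$ such that $\Omega_\beta$ meets $B_{-\cC}vB_\cD$.
\end{prop}

\begin{proof}
We have $a_{\eta_s}na_{\xi_s}=a_\eta(a_{su}na_{su}^{-1})a_\xi$. The Jacobian of the conjugation is $e^{s\sum_\beta\beta(u)}$, which is exactly the change in the normalising factor. Hence
\[
J_{\cC,\cD}(\eta_s,\xi_s)=e^{\rho_\cC(\eta)+\rho_\cD(\xi)}\int_{\{|z_\beta|\leq e^{s\beta(u)/2}\}}f_t(a_\eta na_\xi)\,dn .
\]
Differentiating at $s=0$ gives \eqref{var} at $s=0$. Any point of the transfer can be taken as its origin.

The multiplication $B_{-\cC}\times N\times B_\cD\to G_\bC$ is a submersion, so $N$ is transverse to all the double cosets. Conjugation by $\exp\fh$ preserves the double cosets and moves the hypersurface $\{|z_\beta|=1\}$ of $N$ transversally. This hypersurface is therefore also transverse to all the double cosets. Covering $\Omega_\beta$ by neighbourhoods as in Lemma \ref{loc} gives the upper bound in \eqref{face}.

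Both $B_{-\cC}$ and $B_\cD$ contain the root subgroup of $-\beta$, so $\exp E_\beta\in B_{-\cC}s_\beta B_\cD$. This point is interior to $\Omega_\beta$, and Lemma \ref{loc} gives the lower bound.
\end{proof}

\subsection{A rearrangement inequality}\label{s62}
For $\epsilon\in\{0,1\}$, put
\[
e(y,x)=1+\frac{(xy)_-}t,\qquad
\mu^\epsilon(y,x)=\begin{cases}\epsilon+\min(|x|,|y|)&\text{if }xy>0,\\1&\text{if }xy\leq0,\end{cases}
\]
\[
\phi^\epsilon(y,x)=\frac{(\epsilon+|x|)(\epsilon+|y|)}{\mu^\epsilon(y,x)\,e(y,x)} .
\]
If $|x|,|y|=O(t)$, then $\phi^1\asymp\phi_t$. If also $|x|,|y|\geq1$, then $\phi^0\asymp\phi_t$. All these functions are unchanged when $(y,x)$ is replaced by $(-y,-x)$.

\begin{lem}\label{rearr}
Let $y_1\leq y_2$ and $x_1\geq x_2$, and put $\Delta=(y_2-y_1)(x_1-x_2)$. Write $e_{ij}=e(y_i,x_j)$ and $\mu^\epsilon_{ij}=\mu^\epsilon(y_i,x_j)$. Then
\[
1\leq\frac{e_{11}e_{22}}{e_{12}e_{21}}\leq\Big(1+\frac\Delta t\Big)^2,\qquad\mu^1_{11}\mu^1_{22}\leq\mu^1_{12}\mu^1_{21}.
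\]
\end{lem}

\begin{proof}
Put $n_{ij}=(x_jy_i)_-$. Since $(xy)_-=y_+x_-+y_-x_+$, the quantity $n_{11}+n_{22}-n_{12}-n_{21}$ equals
\[
\big((y_2)_+-(y_1)_+\big)\big((x_2)_--(x_1)_-\big)+\big((y_1)_--(y_2)_-\big)\big((x_1)_+-(x_2)_+\big),
\]
which lies in $[0,\Delta]$. Next, $n_{11}n_{22}=n_{12}n_{21}$ unless $y_1<0<y_2$ and $x_2<0<x_1$. In that case, $n_{12}=n_{21}=0$ and $n_{11},n_{22}\leq\Delta$. Expanding the products gives the bounds on the $e_{ij}$.

For the last inequality, write
\[
\mu^1(y,x)=\min(1+y_+,1+x_+)\,\min(1+y_-,1+x_-).
\]
Apply to each factor the inequality $\min(a,b')\min(a',b)\leq\min(a,b)\min(a',b')$, valid for $0<a\leq a'$ and $0<b\leq b'$.
\end{proof}

Let $\beta$ be an inversion, and replace $\xi$ by $s_\beta\xi$. Then $|\eta+\xi|^2$ increases by $4x_\beta y_\beta/|\beta|^2$. The factors of $\Phi$ attached to the roots orthogonal to $\beta$ do not change. Up to sign, the other roots different from $\beta$ fall into pairs
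\begin{equation}\label{pairs}
\alpha_1,\quad\alpha_2=s_\beta\alpha_1=\alpha_1+k\beta,\qquad k\in\{1,2,3\}.
\end{equation}
For such a pair, put $y_i=\alpha_i(\eta)$ and $x_i=\alpha_i(\xi)$. Then $y_2-y_1=ky_\beta$ and $x_1-x_2=kx_\beta$, and the reflection exchanges $x_1$ and $x_2$. By Lemma \ref{rearr}, there is $c>0$ such that
\begin{equation}\label{fold}
\Phi(\eta,s_\beta\xi)\lesssim\frac{1+x_\beta+y_\beta}{\phi_t(y_\beta,-x_\beta)}\,e^{-cx_\beta y_\beta/t}\,\Phi(\eta,\xi)\lesssim\Phi(\eta,\xi).
\end{equation}
The Bruhat order is generated by these reflections, so \eqref{fold} proves the second assertion of Theorem \ref{key}.

\subsection{The upper bound}\label{s63}
We may assume that $\cC=\fh_+$ and $\cD=w\fh_+$, with $w\neq1$. Take the transfer with $u=\xi$, and let $s_1$ be the largest $s\in[0,1]$ such that $\eta_s\in\cC$. Along this path, the factors of $\Phi$ attached to the inversions decrease up to a bounded factor, and the other factors are constant.

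\emph{The end point.}
If $s_1=1$, then $\xi_{s_1}=0$, and \eqref{slow} gives $J_{\cC,\cD}\asymp\Phi$ at the end point. Otherwise, some inversion $\alpha$ which is simple for $\cC$ vanishes on $\eta_{s_1}$. The group $N$ is the product of the root subgroup of $\alpha$, which commutes with $a_{\eta_{s_1}}$, and of the group attached to $(s_\alpha\cC,\cD)$. So $J_{\cC,\cD}\asymp J_{s_\alpha\cC,\cD}$ at the end point, and the induction hypothesis applies. In both cases,
\begin{equation}\label{end}
J_{\cC,\cD}(\eta_{s_1},\xi_{s_1})\lesssim\Phi(\eta,\xi).
\end{equation}

\emph{The faces.}
Let $\beta$ be an inversion, and suppose that $n\in\Omega_\beta$ lies in $B_{-\cC}vB_\cD$. Put $w'=vw$. Then $nw\in BwB\cap B^-w'B$, so $w'\leq w$. We claim that there is an inversion $\gamma$ with
\begin{equation}\label{chev}
w'\leq s_\gamma w,\qquad x_\beta\lesssim x_\gamma .
\end{equation}

Expand $w^{-1}\xi$ in the fundamental weights. Among the fundamental weights $\omega$ with $\beta(w\omega)\neq0$, choose the one with the largest coefficient $\xi_\omega$. Then $x_\beta\lesssim\xi_\omega$. Since $z_\beta\neq0$, the element $n$ does not stabilise the line through the extremal vector $wv_\omega$. So $nwv_\omega$ has a component of weight strictly higher than $w\omega$. All the weights occurring in $nwv_\omega$ are at most $w'\omega$, because $nw\in B^-w'B$. Hence $w'\omega\neq w\omega$.

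On the Schubert variety $\overline{BwB}/B$, consider the extremal coordinate of weight $w\omega$. By Chevalley's formula, its zero set is the union of the Schubert divisors indexed by the $s_\gamma w$ with $\gamma(w\omega)\neq0$. This zero set contains the point $w'B$. So $w'\leq s_\gamma w$ for such a root $\gamma$, and $x_\gamma\gtrsim\xi_\omega$. This proves \eqref{chev}.

By \eqref{var}, \eqref{face}, \eqref{chev}, the induction hypothesis, and the monotonicity of $\Phi$ in the Bruhat order,
\[
-\frac d{ds}J_{\cC,\cD}(\eta_s,\xi_s)\lesssim\sum_\gamma x_\gamma\,\Phi(\eta_s,s_\gamma\xi_s).
\]

\emph{Integration.}
Fix $\gamma$, and put $x=x_\gamma$, $y=y_\gamma$, $x(s)=(1-s)x$ and $y(s)=y-sx$. By \eqref{fold},
\[
\Phi(\eta_s,s_\gamma\xi_s)\lesssim\frac{\Phi(\eta,\xi)}{\phi_t(y,-x)}\,\big(1+x(s)+y(s)\big)\,e^{-cx(s)y(s)/t}.
\]
We have $xs_1\leq\min(x,y)$ and $\frac d{ds}\big(x(s)y(s)\big)=-x\,\big(x(s)+y(s)\big)$. Therefore
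\[
\int_0^{s_1}x\,\big(1+x(s)+y(s)\big)e^{-cx(s)y(s)/t}\,ds\leq\min(x,y)+\min(xy,t/c)\lesssim\phi_t(y,-x).
\]
Together with \eqref{end}, this gives $J_{\cC,\cD}\lesssim\Phi$.

\subsection{The lower bound}\label{s64}
For regular $\eta$ and $\xi$, define $\Phi^0$ in the same way as $\Phi$, with $\phi^0$ in place of $\phi_t$. We will prove that
\begin{equation}\label{low}
J_{\cC,\cD}(\eta,\xi)\gtrsim\Phi^0(\eta,\xi).
\end{equation}
This is enough. Indeed, translate $\eta$ and $\xi$ by fixed vectors of $\cC$ and $\cD$, so that all roots take values of modulus at least $1$ on them. This changes $J$ and $\Phi$ by bounded factors, and afterwards $\Phi^0\asymp\Phi$.

Inequality \eqref{low} is clear when there is no inversion. Otherwise, put
\[
m=\min_\beta\min(x_\beta,y_\beta)>0,
\]
where $\beta$ runs over the inversions. By \eqref{var}, $J$ does not increase along a transfer. Along a transfer, the factor of $\Phi^0$ attached to a root with the same sign on $\cC$ and $\cD$ stays comparable to the constant $|\alpha(\eta+\xi)|$. The factor attached to an inversion stays comparable to $\min(t,x_\beta y_\beta)$.

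\emph{Step 1: choice of an inversion.}
We show that, after a bounded number of transfers which change $\Phi^0$ by bounded factors, some inversion $\beta$ satisfies
\begin{equation}\label{good}
\min(x_\beta,y_\beta)\lesssim m,\qquad x_\beta y_\beta\lesssim t .
\end{equation}

Let $\mathcal A$ be the set of inversions with $x_\beta y_\beta\leq t$. If some $\beta\in\mathcal A$ has $\min(x_\beta,y_\beta)\leq12m$, we are done. Suppose not. The two chambers play symmetric roles, so we may assume that $m=x_\gamma$ for an inversion $\gamma$. Write $-\gamma$ as a sum of simple roots of $\cD$. One of them is the negative of an inversion. By the minimality of $m$, we may therefore assume that $-\gamma$ is simple for $\cD$. Note that $\gamma\notin\mathcal A$.

Take for $u$ the vector on which $-\gamma$ has the value $m$ and the other simple roots of $\cD$ vanish. Then $|\alpha(u)|\leq6m$ for every root $\alpha$, and $x_\gamma$ would reach $0$ at $s=1$. Stop the transfer at the first time $s<1$ at which an inversion outside $\mathcal A$ satisfies $x_\beta y_\beta=t$. The factors of $\Phi^0$ attached to the inversions outside $\mathcal A$ have remained comparable to $t$. For $\beta\in\mathcal A$, the numbers $x_\beta$ and $y_\beta$ have decreased by a factor of at most $2$. So $\Phi^0$ has changed by a bounded factor, and $\mathcal A$ has grown. We repeat this with the new value of $m$. The process ends after at most $|R_+|$ rounds, which proves \eqref{good}.

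Every inversion is a nonnegative combination of the inversions which span extreme rays of the cone generated by all inversions. Replacing $\beta$ by one that occurs in its expansion, we keep \eqref{good} and may assume that $\beta$ is extreme. By symmetry, we may also assume that $x_\beta\lesssim m$.

\emph{Step 2: a balancing transfer.}
Let $\gamma_j$ be the simple roots of $\cD$, with dual basis $\gamma_j^*$, and let $h$ be the largest height of a root. Put
\[
u_\cD=\frac1{4h}\sum_j\min(\gamma_j(\xi),m)\,\gamma_j^* .
\]
For a root $\alpha$ which is positive on $\cD$,
\[
\frac1{4h}\min(\alpha(\xi),m)\leq\alpha(u_\cD)\leq\frac14\min(\alpha(\xi),m).
\]
Define $u_\cC$ from $(\cC,\eta)$ in the same way, and put $u=u_\cD-u_\cC$.

For every inversion $\alpha$, we have $m/2h\leq-\alpha(u)\leq m/2$. For a root $\alpha$ which is positive on both chambers, and $0\leq s\leq1$,
\[
\alpha(\eta_s)\geq\tfrac34\alpha(\eta)+\tfrac s{4h}\min(\alpha(\xi),m),\qquad
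\alpha(\xi_s)\geq\tfrac34\alpha(\xi)+\tfrac s{4h}\min(\alpha(\eta),m).
\]
So $u$ defines a transfer for $0\leq s\leq1$, along which $\Phi^0$ changes by a bounded factor. Moreover, for $\frac12\leq s\leq1$ and every root $\alpha$,
\begin{equation}\label{bal}
\min(|\alpha(\eta_s)|,m)\asymp\min(|\alpha(\xi_s)|,m).
\end{equation}

\emph{Step 3: the reflection.}
We claim that for $\frac12\leq s\leq1$,
\begin{equation}\label{gain}
\Phi^0(\eta_s,s_\beta\xi_s)\gtrsim m^{-1}\Phi^0(\eta_s,\xi_s).
\end{equation}
Since $x_\beta y_\beta\lesssim t$, the reflection changes the Gaussian by a bounded factor. It multiplies the factor attached to $\beta$ by at least a constant times $1/\min(x_\beta,y_\beta)$, and hence by at least a constant times $1/m$.

Consider a pair \eqref{pairs}, evaluated at $(\eta_s,\xi_s)$. By Lemma \ref{rearr}, $e_{12}e_{21}\leq e_{11}e_{22}$. It remains to prove that
\begin{equation}\label{mu0}
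\mu^0_{12}\,\mu^0_{21}\lesssim\mu^0_{11}\,\mu^0_{22}.
\end{equation}

If $|x_1|\geq2(x_1-x_2)$, then $x_1$ and $x_2$ have the same sign and are comparable, and \eqref{mu0} is clear. Otherwise $|x_1|,|x_2|\lesssim m$, and \eqref{bal} gives
\[
\min(|y_i|,|x_j|)\asymp\min(|x_i|,|x_j|)\qquad(i,j=1,2).
\]
Thus, whenever $y_i$ and $x_j$ have the same sign, $\mu^0_{ij}$ is comparable to $|x_i|$ if $i=j$, and to $\min(|x_1|,|x_2|)$ if $i\neq j$. Inequality \eqref{mu0} follows, provided that its two sides contain the same number of factors of this kind.

These two numbers can differ only if $y_1<0<y_2$ and $x_2<0<x_1$. In that case, $-\alpha_1$ and $\alpha_2$ would be inversions with sum $k\beta$. This is impossible, because $\beta$ is extreme. So \eqref{mu0} holds, and \eqref{gain} follows.

\emph{Conclusion.}
By \eqref{var}, \eqref{face}, the induction hypothesis, and \eqref{gain},
\[
J_{\cC,\cD}(\eta,\xi)\gtrsim|\beta(u)|\int_{1/2}^1J_{\cC,s_\beta\cD}(\eta_s,s_\beta\xi_s)\,ds
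\gtrsim m\int_{1/2}^1\Phi^0(\eta_s,s_\beta\xi_s)\,ds\gtrsim\Phi^0(\eta,\xi).
\]
This proves \eqref{low}. The proofs of Theorem \ref{key} and of Theorem \ref{main} are complete.\qed

\end{document}
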